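\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\ep{\varepsilon}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\numberwithin{equation}{section}

\title{\bf The Bernstein problem for surfaces with\\ prescribed mean curvature in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the complete graphs in $\R^3$ whose mean curvature is a prescribed function $\cH$ of the Gauss map, when $\cH$ is positive on the upper hemisphere and has a simple zero along the equator. No symmetry is assumed. Such a graph is a flat cylinder, an entire strictly convex graph, or a wing over a strip, and the wings are classified by an explicit function of one variable. For translating solitons this recovers theorems of Wang, Spruck-Xiao and Hoffman-Ilmanen-Mart\'in-White. For other $\cH$ there are complete mean convex graphs of negative curvature, and we determine exactly when this happens. When $\cH$ is positive on the closed hemisphere we prove that there is at most one complete graph, and we give a first order condition, with optimal constant, for the existence of height estimates.
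\end{abstract}

\section{Introduction}

Given a function $\cH$ on $\S^2$, an oriented surface in $\R^3$ with Gauss map $\eta$ is called an \emph{$\cH$-surface} if its mean curvature equals $\cH\circ\eta$. In this paper $\cH$ is of class $C^2$, surfaces are connected, and graphs $z=u(x,y)$ are oriented upwards. Thus, an $\cH$-graph is a solution of
\begin{equation}\label{eq}
\cM[u]:=a^{ij}(Du)\,u_{ij}=f(Du),
\end{equation}
where
$$a^{ij}(p)=\delta_{ij}-\frac{p_ip_j}{1+|p|^2},\qquad f(p)=2\sqrt{1+|p|^2}\ \cH\Big(\frac{(-p,1)}{\sqrt{1+|p|^2}}\Big).$$

Closed $\cH$-surfaces have been studied since the work of Alexandrov \cite{Al}. The theory of complete $\cH$-surfaces was set up by Bueno, G\'alvez and Mira \cite{BGM1}, as a common extension of the theories of constant mean curvature (CMC) surfaces and of translating solitons of the mean curvature flow. Complete graphs play a central role in it. They are the basic examples of complete stable $\cH$-surfaces, and they are the obstruction to the height estimates on which the structure theorems of \cite{BGM1} depend. The \emph{Bernstein problem} asks for a description of all of them.

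For translating solitons, that is, for $f\equiv1$, the answer took several papers. Wang \cite{Wa} proved that the rotational bowl is the only entire convex solution. Shahriyari \cite{Sh} restricted the possible domains. Spruck and Xiao \cite{SX} proved that all complete mean convex translators in $\R^3$ are convex. Hoffman, Ilmanen, Mart\'in and White \cite{HIMW} then showed that the only other complete graphs are the tilted grim reapers and one $\Delta$-wing over each strip of width greater than $\pi$; see also \cite{BLT} for the existence. Convexity is a delicate property even in this case: it fails for entire solutions in eight or more variables \cite{DPW}, and for the planar Dirichlet problem \cite{LLMQ}. For general $\cH$, flat and rotational examples were studied in \cite{BGM1,BGM2}, but we know of no classification of complete graphs without an invariance assumption. The proofs for translators use a Simons type identity and Alexandrov reflection, and neither tool survives a general perturbation of $\cH$.

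Our aim is to solve the Bernstein problem for the two classes of functions $\cH$ that are modeled on translators and on CMC surfaces. Let $\S^2_+$ be the open upper hemisphere and $S^1$ the equator. We say that $\cH$ is \emph{of soliton type} if
$$\cH>0\ \text{ on }\S^2_+,\qquad \cH=0\ \text{ and }\ \nabla_\S\cH\neq0\ \text{ on }S^1.$$
In that case $f$, seen as a function of the unit normal, extends to a positive $C^1$ function on $\overline{\S^2_+}$. For each unit vector $e\in\R^2$ and each $c\in\R$ there is, up to translation, one complete flat $\cH$-graph with $u_e\equiv c$. We call it a \emph{grim cylinder} of direction $e$ and slope $c$. Its domain is a strip parallel to $e$, of width
\begin{equation}\label{width}
w_e(c)=\int_\R\frac{(1+c^2)\,dq}{(1+c^2+q^2)\,f(ce+qe^\perp)}.
\end{equation}
These widths govern the classification.

\begin{teo}\label{main}
Let $\cH$ be of soliton type, and let $\Sigma$ be a complete immersed $\cH$-surface whose Gauss image lies in $\overline{\S^2_+}$. Then $\Sigma$ is a vertical plane, a grim cylinder, or one of the following graphs.
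\begin{enumerate}
\item A \emph{wing}. Its domain is a strip, of width $b$ and parallel to $e$, say. Its gradient is a diffeomorphism onto $\{p:\langle p,e\rangle\in I\}$, where $I$ is a bounded connected component of $\{c:w_e(c)\neq b\}$. Its Gaussian curvature is everywhere positive if $w_e<b$ on $I$, and everywhere negative if $w_e>b$ on $I$.
\item A \emph{bowl}, that is, an entire strictly convex graph of quadratic growth.
\end{enumerate}
For every $e,b,I$ as above there is exactly one wing, up to translation. There is always a bowl, and it is unique up to translation if $|\nabla_\S\cH|$ is constant on $S^1$.
\end{teo}

In particular, the Spruck-Xiao theorem holds for all entire graphs, but not for all complete ones.

\begin{cor}\label{coro}
Let $\cH$ be of soliton type. Every entire $\cH$-graph is strictly convex. All complete $\cH$-graphs are convex if and only if all the sets $\{c:w_e(c)\leq b\}$ are connected.
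\end{cor}

If $\cH(\xi)=\mathfrak h(\xi_3)$ is rotationally symmetric, the list in Theorem \ref{main} is explicit. The only entire graph is the rotational one, and
$$w_e(c)=\int_{-\pi/2}^{\pi/2}\frac{\cos\theta\,d\theta}{2\,\mathfrak h(\cos\theta/\sqrt{1+c^2})}.$$
For $2\mathfrak h(s)=s$ this is $\pi\sqrt{1+c^2}$, and we get a new proof of the classification of translating graphs. For $2\mathfrak h(s)=s/(1+4s^2)$ it is $\pi(3+c^2)/\sqrt{1+c^2}$. In this second case, every strip of width $b\in[2\sqrt2\,\pi,3\pi)$ carries a complete $\cH$-graph with positive mean curvature and negative Gaussian curvature.

Our second theorem deals with positive functions. As in \cite[Definition 3.4]{BGM1}, we say that $\cH$-graphs have a \emph{uniform height estimate} if those with boundary in $\{z=0\}$ stay within a fixed distance of that plane.

\begin{teo}\label{positive}
Let $\cH>0$ on $\overline{\S^2_+}$. Up to translation there is at most one complete $\cH$-graph. It is strictly convex and asymptotic to a vertical cylinder over a closed convex curve, and it exists if and only if there is no uniform height estimate. It does not exist if
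\begin{equation}\label{crit}
\langle\nabla_\S\cH,e_3\rangle<2\cH\quad\text{on }S^1,
\end{equation}
and this conclusion fails if equality is allowed in \eqref{crit}.
\end{teo}

Condition \eqref{crit} improves \cite[Corollary 3.8]{BGM1}, which asks for rotational symmetry and $\mathfrak h'(0)\leq0$. It holds whenever $\cH$ is symmetric with respect to $S^1$, so hypothesis (b) of \cite[Theorem 3.12]{BGM1} is redundant.

We do not treat functions that vanish on a part of $S^1$ only, or to higher order. We also do not count the bowls when $|\nabla_\S\cH|$ varies along $S^1$. Uniqueness should not be expected there in general, because the level curves then follow an anisotropic curvature flow, and such flows can have several self-similar solutions \cite{Ya}.

The paper is organized as follows. In {\bf Section \ref{sec:basic}} we collect the basic tools, and show that for $\cH$ of soliton type every complete multigraph is a graph over a strip, a half-plane or the plane.

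In {\bf Section \ref{sec:strips}} we classify the graphs over strips. We control the sign of the curvature by counting tangencies with grim cylinders. This way of counting goes back to Rad\'o, and was applied to translators in \cite{HIMW,HMW}. The key step is Proposition \ref{noloss}, which says that the width of the domain cannot drop in a limit. Wang \cite{Wa} proved a result of this kind for convex translators. Here convexity is not available, and we replace it by a height estimate over convex hulls.

In {\bf Section \ref{sec:entire}} we prove that the remaining graphs are bowls, and we finish the proof of Theorem \ref{main}. In {\bf Section \ref{sec:pos}} we prove Theorem \ref{positive}.

\section{Basic properties of complete $\cH$-graphs}\label{sec:basic}

We write $X=(x,y)$ for the points of $\R^2$, $D(X,r)$ for open disks, and $\nu=\langle\eta,e_3\rangle$. A surface with $\nu>0$ is a \emph{multigraph}. A solution of \eqref{eq} is \emph{complete} if its graph is. Our hypotheses on $\cH$ are preserved by orthogonal changes of the coordinates $(x,y)$, which we make freely.

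\subsection{Limits of $\cH$-graphs}\label{sec:limits}

We use three results of \cite{BGM1}. First, the second fundamental form $\sigma$ of an $\cH$-surface with $\nu\geq0$ is bounded, at intrinsic distance at least $d$ from the boundary, by a constant that depends only on $\cH$ and $d$ (Theorem 3.2 and Remark 3.3). Second, a sequence of such surfaces through the origin, whose boundaries are at diverging distance from it, subconverges to a complete $\cH$-surface (Theorem 2.14). We always keep only the component of the limit through the origin. Third (Corollary 4.3),
\begin{equation}\label{jac}
\cL\nu:=\Delta\nu+2\langle\nabla_\S\cH(\eta),\nabla\nu\rangle+|\sigma|^2\nu=0 .
\end{equation}
By the maximum principle, a complete $\cH$-surface with $\nu\geq0$ is therefore either a multigraph or a vertical cylinder $\gamma\times\R$, where $\gamma$ has curvature $2\cH(\eta)$. If $\cH$ is of soliton type, this cylinder is a plane.

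The same argument shows that a locally bounded sequence of solutions of \eqref{eq} has locally bounded gradients, since otherwise a limit would contain arbitrarily long vertical segments. Hence such a sequence subconverges in $C^2_{\rm loc}$.

\subsection{Critical points and a uniqueness principle}\label{sec:nodal}

Let $v$ be the difference of two solutions of \eqref{eq}, or a directional derivative of one, on a simply connected domain. Assume that $v$ is not constant. It solves a linear elliptic equation without zero order term, so it has no local extrema. Near a critical point $P$, and after a linear change of coordinates, $v-v(P)$ is asymptotic to a homogeneous harmonic polynomial of some degree $k\geq2$, see \cite{Be}. Thus $P$ is an isolated zero of $Dv$ of index $1-k$, and $k=2$ if and only if $D^2v(P)\neq0$. By the maximum principle, the $2k$ sectors at $P$ lie in different components of $\{v\neq v(P)\}$, and $v-v(P)$ changes sign at least $2k$ times on every Jordan curve around $P$.

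The next lemma uses Alexandrov's observation \cite{Al} that the difference of two solutions, parametrized by their normals, is a saddle.

\begin{lem}\label{legendre}
Let $u_1,u_2$ solve \eqref{eq}. Assume that their gradients are diffeomorphisms onto the same domain $\mathcal G$, with Jacobians of the same sign, and write $(Du_j)^{-1}=(x_j,y_j)$. If $y_1-y_2\to0$ along every divergent sequence of $\mathcal G$, then the two graphs differ by a translation.
\end{lem}
\begin{proof}
Let $\Phi=(Du_1)^{-1}-(Du_2)^{-1}$, and let $S_j$ be the Hessian of $u_j$ at the point where $Du_j=p$. Then $D\Phi=S_1^{-1}(S_2-S_1)S_2^{-1}$ and $a^{ij}(p)(S_2-S_1)_{ij}=0$. So at each point either $\det D\Phi<0$ or $D\Phi=0$.

Suppose that $\{y_1-y_2>\ep\}$ has a component $V$, for some $\ep>0$. Then $V$ is relatively compact, $\Phi(V)$ is bounded and $\Phi(\partial V)\subset\{y=\ep\}$. Hence $\Phi|_V$ has degree zero over $\{y>\ep\}$. As $\det D\Phi\leq0$, Sard's theorem gives $\det D\Phi=0$ on $V$. So $\Phi$ is constant on $V$, which is absurd. By symmetry $y_1=y_2$. Then $\det D\Phi\equiv0$, and $\Phi$ is constant.
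\end{proof}

\subsection{The domain of a complete graph}

From here to the end of Section \ref{sec:entire}, $\cH$ is of soliton type, and we fix constants with $0<f_0<f<f_1$.

\begin{lem}\label{steep}
Let $\Sigma$ be a complete $\cH$-multigraph, locally written as $z=u(x,y)$.
\begin{enumerate}
\item[(a)] $\eta$ is Lipschitz for the metric $dx^2+dy^2$.
\item[(b)] For all $L,\ep>0$ there is $\Lambda=\Lambda(\cH,L,\ep)$ with the following property. If $|Du(P)|\geq\Lambda$, then the level curve through $P$ can be followed for a length $L$ in both directions, and $\nu+|\eta-\eta(P)|<\ep$ along it.
\end{enumerate}
\end{lem}
\begin{proof}
The curvature bound, Harnack's inequality and the interior estimates for \eqref{jac} give $|\nabla\nu|\leq C\nu$. The shape operator has trace $f\nu$, and it sends the tangent part of $e_3$ to $-\nabla\nu$. So $|\sigma|\leq C\nu$ where $\nu\leq1/2$, and hence everywhere. Assertion (a) follows because the vertical projection shrinks lengths at most by the factor $\nu$. Assertion (b) follows by integrating both inequalities along the level curve.
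\end{proof}

For translating graphs, the list of domains below is in \cite{Sh}. The continuation argument in the proof is adapted from \cite{HRS}.

\begin{pro}\label{domain}
A complete $\cH$-multigraph is a graph over a domain $\Omega$ which is a strip, a half-plane or $\R^2$. The map $\eta$ extends continuously to $\overline\Omega$, and on each boundary line it is a constant horizontal vector normal to that line. Locally uniformly along the line, $u\to+\infty$ if this vector points into $\Omega$, and $u\to-\infty$ otherwise.
\end{pro}
\begin{proof}
Let $T\subset\{y\geq0\}$ be a closed triangle with a side $\ell$ in $\{y=0\}$. Suppose that $T$ minus the interior of $\ell$ lifts to the surface. By Lemma \ref{steep}, $\eta$ extends continuously to $T$. We claim that $\nu>0$ on $\ell$, so that all of $T$ lifts, by completeness.

Assume that $\nu(Q)=0$ at some interior point $Q$ of $\ell$. The level arcs through $Q+(0,s)$ converge as $s\to0$ to a segment orthogonal to $\eta(Q)$, and $\nu\to0$ along them. This segment cannot enter the interior of $T$, so it is contained in $\{y=0\}$. For small $s$ these arcs form a horizontal graph $y=v(x,z)$, with $x$ in a fixed small interval. We have $v_z\neq0$ because $\nu>0$, and $v\to0$ as $s\to0$. Hence $v>0$, and the arcs belong to the lift of $T$. So $\nu=0$ near $Q$ in $\ell$. The zero set of $\nu$ is thus open and closed in $\ell$, and it omits the endpoints. This proves the claim.

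It follows by continuity that a triangle lifts whenever two of its sides do. So any two points of the surface are joined by a lifted segment, and the surface is a graph over a convex domain $\Omega$. If $Q\in\partial\Omega$, then $\nu(Q)=0$ by completeness. By Lemma \ref{steep}, the line through $Q$ orthogonal to $\eta(Q)$ lies in $\partial\Omega$, and $\eta$ is constant on it. Near this line $u$ is monotone in the normal direction, and so it diverges, again by completeness.
\end{proof}

\subsection{Grim cylinders}

Take coordinates with $e=(1,0)$. A function $G=cx+\psi(y)$ solves \eqref{eq} if and only if
\begin{equation}\label{ode}
(1+c^2)\,\psi''=(1+c^2+\psi'^2)\,f(c,\psi').
\end{equation}
A maximal solution $\psi$ is strictly convex, is defined on an interval of length $w_e(c)$, and tends to $+\infty$ at both ends. The function $w_e$ is continuous, and
\begin{equation}\label{wbound}
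\pi\sqrt{1+c^2}/f_1\leq w_e(c)\leq\pi\sqrt{1+c^2}/f_0 .
\end{equation}
At each point of an $\cH$-graph there is one tangent grim cylinder of each direction.

\begin{lem}\label{sign}
Let $u$ be a complete solution on $\Omega$. Assume that, whenever a grim cylinder $G$ is tangent to $u$ at a point $P$ and its direction is not parallel to a line of $\partial\Omega$, we have $D^2u(P)\neq D^2G(P)$. Then either $u$ is a grim cylinder, or $\det D^2u$ never vanishes.
\end{lem}
\begin{proof}
Suppose that $Du_e(P)=0$, and let $G$ be the grim cylinder of direction $e$ tangent at $P$. Both Hessians at $P$ are multiples of $e^\perp\otimes e^\perp$, so they agree by \eqref{eq}. Hence $e$ is parallel to a boundary line. If $u_e$ were not constant, $P$ would be a zero of $Du_e$ of non-zero index. Then $Du_{e'}$ would have a zero for all $e'$ near $e$, which we have just excluded. So $u_e$ is constant, and $u$ is a grim cylinder.
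\end{proof}

\section{Complete $\cH$-graphs over strips}\label{sec:strips}

\subsection{Tangencies with grim cylinders}

\begin{pro}\label{count}
Let $u$ be a complete solution on a strip $\Omega$. Then $u\to+\infty$ on both boundary lines. If $G$ is a grim cylinder whose direction is not parallel to $\Omega$, then $u-G$ has exactly one critical point. Moreover, either $u$ is a grim cylinder or $\det D^2u$ never vanishes.
\end{pro}
\begin{proof}
Write $G=cx+\psi(y)$. The field $D(u-G)=(u_x-c,u_y-\psi')$ is defined on a parallelogram. By Proposition \ref{domain}, $|u_x|\to\infty$ uniformly at the two sides contained in $\partial\Omega$. Move these sides slightly inwards. On the remaining region $Du$ is bounded, so $u_y-\psi'$ tends to $-\infty$ at the top side and to $+\infty$ at the bottom side. Hence the total index of the field is $-1$ if $u\to+\infty$ on both lines of $\partial\Omega$, and it is $0$ or $1$ otherwise.

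All zeros have negative index, and there is a zero if $G$ is chosen tangent to $u$. So the first case holds. Then for every $G$ there is exactly one zero, of index $-1$, and Lemma \ref{sign} applies.
\end{proof}

\subsection{Two height estimates}

Put $B=14/f_0$ and let $\Lambda\geq1$. Let $d$ be an affine function on $\R^2$ with $|Dd|=1$. Let $g(X)$ and $\chi(s)$ be convex functions with
$$|Dg|\leq\Lambda,\qquad\Delta g\leq2/B,\qquad\chi''\leq3(1+\chi'^2)/B,$$
and define $\phi=g+\Lambda^2\chi(d/\Lambda)$. If $n=Dd$, then $\Lambda\chi'=\phi_n-g_n$, and so
$$a^{ij}(D\phi)n_in_j\leq\frac{2\Lambda^2}{2\Lambda^2+\phi_n^2}\leq\frac4{1+\chi'^2}.$$
Therefore
\begin{equation}\label{super}
\cM[\phi]\leq\Delta g+\frac{4\chi''}{1+\chi'^2}\leq f_0 .
\end{equation}
In particular, $u-\phi$ has no local maximum if $u$ solves \eqref{eq}. In the next two lemmas $u$ is any solution, complete or not, on a convex domain $\Omega$.

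\begin{lem}\label{bridge}
Let $[0,R]\times[-2B\Lambda,2B\Lambda]\subset\Omega$, and let $g(x)$ satisfy $|g'|\leq\Lambda$ and $0\leq g''\leq2/B$ on $[0,R]$. If $u\leq g$ on the sides $x=0$ and $x=R$, then $u(x,0)\leq g(x)$ on $[0,R]$.
\end{lem}
\begin{proof}
Use \eqref{super} with $d=y$ and $\chi(s)=-B\log\cos(s/B)$.
\end{proof}

\begin{lem}\label{hull}
Let $\Gamma\subset\Omega$ be path connected, with $u\leq t+\Lambda|X|$ on $\Gamma$. If the convex hull $\conv\Gamma$ contains $D(Z,\delta)$, then
$$u(Z)\leq t+\Lambda|Z|+B\Lambda^2\big(1+\log(1+B\Lambda/\delta)\big).$$
\end{lem}
\begin{proof}
By approximation we may assume that $\Gamma$ is compact. We may also assume that $Z\notin\Gamma$. Let $Q=\conv\Gamma$, and let $V$ be the component of ${\rm int}(Q)\setminus\Gamma$ that contains $Z$. The components of $\partial Q\setminus\Gamma$ are open segments. At most one of them meets $\partial V$, since an arc in $V$ joining two of them would disconnect $\Gamma$. So $\partial V$ lies in the union of $\Gamma$ and a supporting line of $Q$.

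Let $d$ be the distance to this line, and take
$$g=t+\Lambda\sqrt{B^2\Lambda^2+|X|^2},\qquad\chi(s)=B\log(1+B/s).$$
These functions are admissible in \eqref{super}, since $\chi''\leq3\chi'^2/B$ for $s\leq B$ and $\chi''\leq1/B$ for $s\geq B$. We have $u\leq\phi$ on $\Gamma$ and $\phi=+\infty$ on the line. So $u\leq\phi$ on $V$, and the estimate follows from $d(Z)\geq\delta$.
\end{proof}

\subsection{Convergence of the domains}

Let $u_i$ be complete solutions on domains $\Omega_i$, with $u_i(0)=0$ and $Du_i(0)$ bounded. By Section \ref{sec:limits} and Proposition \ref{domain}, a subsequence converges in $C^2_{\rm loc}(\Omega)$ to a complete solution $u$ on some domain $\Omega$. A priori $\Omega$ could be much smaller than the $\Omega_i$.

\begin{pro}\label{noloss}
If $\Omega$ is a strip, then the $\Omega_i$ are strips for large $i$, and they converge to $\Omega$.
\end{pro}
\begin{proof}
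Let $\Omega=\{y_-<y<y_+\}$ and $b=y_+-y_-$. Fix a disk $D_0=D(0,r_0)\subset\subset\Omega$ on which $u_i<1$ for large $i$. We first note the following.

\smallskip
\noindent$(*)$ \emph{Let $\Gamma_i\supset D_0$ be path connected sets on which $u_i\leq C(1+|X|)$, with $C$ independent of $i$. Given $\ep>0$, for large $i$ the set $\conv\Gamma_i$ meets the $y$-axis inside $(y_--\ep,y_++\ep)$.}

\smallskip
\noindent Otherwise infinitely many of these hulls would contain a fixed neighborhood of $(0,y_+)$ or of $(0,y_-)$. By Lemma \ref{hull}, $u$ would be bounded above near that point, contrary to Proposition \ref{count}.

Let $N_i$ and $N_i'$ be the components of $\{u_i<1+\Lambda|x|\}$ and of $\{u_i<1+3\Lambda|x|\}$ that contain $D_0$. Here $\Lambda$ is a large constant that depends only on $\cH$, $b$ and $r_0$. By $(*)$, for large $i$ the set $Q_i=\conv N_i'$ meets the $y$-axis inside $(-b,b)$. As it contains $D_0$,
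\begin{equation}\label{wedge}
Q_i\subset\{|y|\leq b(1+|x|/r_0)\}.
\end{equation}

We claim that $N_i$ projects onto the whole $x$-axis. If not, we may assume that its projection is $(-r',r)$, with $r_0\leq r\leq r'$ and $r<\infty$. By \eqref{wedge} there is a point $Z\in\overline{N_i}$ with abscissa $r$, and $|Z|\leq3br/r_0$. If $Z\in\partial\Omega_i$, then $u_i\to-\infty$ on the boundary line through $Z$, and this line lies in $\overline{N_i}$. That is incompatible with \eqref{wedge} and $x\leq r$. So $Z\in\Omega_i$. Since $Z$ is a rightmost point of $\overline{N_i}$, we have $Du_i(Z)=(p,0)$ with $p\geq\Lambda$.

By Lemma \ref{steep}, if $\Lambda$ is large, the level curve through $Z$ stays within $r_0/2$ of $s\mapsto Z+(0,s)$ for $0\leq s\leq50b$. On this arc $r/2\leq x\leq2r$ and $u_i=1+\Lambda r$, so the arc lies in $N_i'$. Its endpoints and the origin span a triangle in $Q_i\cap\{0\leq x\leq2r\}$, of area at least $\frac12(50br-|Z|r_0/2)\geq24br$. On the other hand, the length of the chord of $Q_i$ with abscissa $x$ is a concave function of $x$. It is positive on $(-r,r)$ and at most $2b$ at $x=0$, so it is at most $6b$ on $[0,2r]$. The area is then at most $12br$. This contradiction proves the claim.

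By the claim and \eqref{wedge}, $\conv N_i$ is a strip. Let $\ell_i$ be the line through the origin parallel to it. Lemma \ref{hull} gives $u_i\leq C+\Lambda|X|$ on $\ell_i$, with $C\geq1$ independent of $i$.

Now let $J_i\subset\Omega_i$ be any compact segment of the $y$-axis that contains the origin. Apply Lemma \ref{hull} to the union of $N_i$ and a small neighborhood of $J_i$. We obtain $u_i\leq C_i+\Lambda|X|$ on the strip $J_i+\ell_i$, for some $C_i$. Let $\Gamma_i$ be the union of $D_0$, $\ell_i$ and two translates of $J_i$ along $\ell_i$, one in each direction. If these translates are far enough, then $u_i\leq C+2\Lambda|X|$ on $\Gamma_i$. As $J_i\subset\conv\Gamma_i$, it follows from $(*)$ that $\Omega_i\cap\{x=0\}$ converges to $(y_-,y_+)$. Since $\Omega_i$ eventually contains each compact subset of $\Omega$, the result follows from Proposition \ref{domain}.
\end{proof}

\subsection{Classification of wings}

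Let $\Omega=\R\times(0,b)$, and write $w=w_e$ for $e=(1,0)$.

\begin{teo}\label{wings}
Let $u$ be a complete solution on $\Omega$ that is not a grim cylinder. Then $Du$ is a diffeomorphism onto $I\times\R$, where $I$ is a bounded component of $\{w\neq b\}$, and $\det D^2u$ has the sign of $b-w$ on $I$. The graph is determined by $I$ up to translation.
\end{teo}
\begin{proof}
Fix $q\in\R$. By Proposition \ref{count}, $\alpha_q=\{u_y=q\}$ is a one-dimensional submanifold. Consider the grim cylinders $qy+\psi(x-s)$, $s\in\R$, of direction $(0,1)$. A point of $\Omega$ is critical for the difference of $u$ and one of them exactly when it lies in $\alpha_q$ and $s=x-(\psi')^{-1}(u_x)$. By Proposition \ref{count} this formula defines a continuous bijection $\alpha_q\to\R$, which is therefore a homeomorphism. As $(\psi')^{-1}$ is bounded, $\alpha_q$ is a single curve that runs from $x=-\infty$ to $x=+\infty$. Along it $u_x$ is strictly monotone, since $\det D^2u\neq0$. Hence $Du$ is injective.

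The function $u_x$ is bounded on $\alpha_q$, for otherwise Lemma \ref{steep}(b) would produce level curves that leave $\Omega$. By Lemma \ref{steep}(a), $\alpha_q$ is then at a positive distance from $\partial\Omega$. Let $c_\pm$ be the limits of $u_x$ along $\alpha_0$ as $x\to\pm\infty$.

By Proposition \ref{noloss}, if $x_i\to\pm\infty$ then a subsequence of $u(x+x_i,y)$, minus constants, converges to a complete solution on all of $\Omega$. The gradient of the limit takes the value $(c_\pm,0)$ on every line $x={\rm const}$, so it is not injective. By the first paragraph, the limit is a grim cylinder $c_\pm x+\psi_\pm(y)$. Therefore $w(c_\pm)=b$, and
\begin{equation}\label{asym}
Du(x,y)\to(c_\pm,\psi_\pm'(y))\quad\text{as }x\to\pm\infty,\ \text{ locally uniformly in }y\in(0,b).
\end{equation}
So $u_x$ has the same limits $c_\pm$ on every $\alpha_q$. Thus $Du(\Omega)=I\times\R$, where $I$ is the open interval between $c_-$ and $c_+$.

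Let $y(c,q)$ be the second component of $(Du)^{-1}$. By \eqref{asym}, $Du$ is bounded on closed substrips of $\Omega$. With Lemma \ref{steep}(a), this gives $y\to0$ as $q\to-\infty$ and $y\to b$ as $q\to+\infty$, uniformly in $c$. It also follows from \eqref{asym} that $y\to(\psi_\pm')^{-1}(q_0)$ as $(c,q)\to(c_\pm,q_0)$. Next, $\partial_qy=u_{xx}/\det D^2u$, and \eqref{eq} gives
$$\partial_qy-\frac{a^{22}}{f}=\frac{a^{ij}u_{xi}u_{xj}}{f\,\det D^2u}.$$
The numerator on the right is positive. By \eqref{width}, the integral of the left side over $q\in\R$ is $b-w(c)$. So $b-w$ has the sign of $\det D^2u$ throughout $I$, and $I$ is a component of $\{w\neq b\}$.

Finally, the sign of $\det D^2u$ and the boundary values of $y(c,q)$ depend only on $I$. Uniqueness then follows from Lemma \ref{legendre}.
\end{proof}

As in \cite{HIMW}, we construct the wings as limits of graphs over long rectangles.

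\begin{teo}\label{exist}
Every bounded component $I$ of $\{w\neq b\}$ corresponds to a complete solution on $\Omega$.
\end{teo}
\begin{proof}
The Dirichlet problem for \eqref{eq} on a bounded convex domain is solvable for all data $\varphi\in C^\infty(\R^2)$. Indeed, constants and paraboloids bound $u$. The barriers $\varphi\pm k^{-1}\log(1+k'd)$, where $d$ is the distance to a supporting line and $k'\gg k\gg1$, bound $Du$ on the boundary. The maximum principle for $u_e$ bounds it inside. So the standard theory \cite[Chapters 11--14]{GT} applies on smooth domains, and the general case follows by approximation.

Let $I=(c_1,c_2)$ and fix $c\in I$. Let $c_jx+\psi_j(y)$, $j=1,2$, be grim cylinders over $\Omega$ with $\psi_j\geq0$. By \eqref{wbound} there is $a>c_2-c_1$ with $w(c\pm a)>b$. Solve \eqref{eq} on $(-R,R)\times(0,b)$ with boundary data $cx+M(R^2-x^2)$, $M>0$. We compare from above with the cylinders of slopes $c_1,c_2$, and from below with cylinders of slopes $c\pm a$ whose domains contain $\overline\Omega$. This gives
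\begin{equation}\label{trap}
-C-a(R-|x|)\leq u-cx\leq\psi_1(y)+\psi_2(y)+a(R-|x|),
\end{equation}
with $C$ independent of $M$ and $R$. As $M\to\infty$ the solutions increase to a solution $u_R$. It satisfies \eqref{trap} and tends to $+\infty$ on the two long sides.

There are positive constants $R_0,\Lambda_0,\delta$, independent of $R$, such that
\begin{equation}\label{tip}
|x|\leq R-R_0,\quad\partial_yu_R=0\qquad\Longrightarrow\qquad|\partial_xu_R|<\Lambda_0,\quad\delta\leq y\leq b-\delta.
\end{equation}
Otherwise Section \ref{sec:limits} would give a complete limit inside the slab $0\leq y\leq b$ which is either a plane $x={\rm const}$, or a graph touching the boundary of the slab.

Let $n_R(x)=\min_y(u_R-cx)$. By \eqref{trap}, $|n_R|\leq C'+a(R-|x|)$. So, along a sequence $R\to\infty$, we can choose $x_R$ with $R-|x_R|\to\infty$ in such a way that the functions $n_R-n_R(x_R)$ are uniformly bounded above, or uniformly bounded below. Namely, we take $x_R=0$ if $\sup|n_R|$ stays bounded, and otherwise a point where $|n_R|\geq\sup|n_R|-1$. Let $P_R$ minimize $u_R$ on $\{x=x_R\}$. By \eqref{tip}, the functions $u_R(x+x_R,y)-u_R(P_R)$ subconverge to a complete solution $u$ on a strip $\Omega'\subset\Omega$.

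We show that $\Omega'=\Omega$. Take $\Lambda>1+\Lambda_0+a+|c|$, and let $N$ be the component of
$$\{u_R<g\},\qquad g=u_R(P_R)+1+\Lambda|x-x_R|,$$
that contains $P_R$.At a rightmost or leftmost point of $\overline N$ we have $\partial_yu_R=0$ and $|\partial_xu_R|\geq\Lambda$. So, by \eqref{tip}, $N$ meets both lines $|x|=R-R_0$. Each interval of intersection contains a zero of $\partial_yu_R$, and hence a point with $y\in[\delta,b-\delta]$. On these two lines, \eqref{trap} gives
$$g-cx\geq(\Lambda-a-|c|)\,|x-x_R|-C-aR_0\to\infty,\qquad u_R-cx\leq\psi_1+\psi_2+aR_0.$$
Thus, for each $\ep\in(0,\delta)$ and large $R$, $N$ contains both segments $\{\pm(R-R_0)\}\times[\ep,b-\ep]$. By Lemma \ref{hull}, our sequence is bounded above on compact subsets of $\Omega$. Since $u\to+\infty$ on $\partial\Omega'$, we get $\Omega'=\Omega$.

By \eqref{tip}, the function $n(x)=\min_y(u-cx)$ is the limit of $n_R(x+x_R)-n_R(x_R)$, so it is bounded on one side. Let $c_\pm$ be the limit slopes of $u$ as in \eqref{asym}, with $c_+=c_-$ if $u$ is a grim cylinder. Then $n(x)/x\to c_\pm-c$ as $x\to\pm\infty$. Hence $c$ lies in the closed interval between $c_-$ and $c_+$. As $w(c)\neq b=w(c_\pm)$, it lies in the interior. So $u$ is not a grim cylinder, and its interval is $I$.
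\end{proof}

\section{Entire $\cH$-graphs}\label{sec:entire}

In Sections \ref{sec:conv} and \ref{sec:quad}, $u$ is a complete solution whose domain $\Omega$ is $\R^2$ or a half-plane.

\subsection{Convexity}\label{sec:conv}

The next lemma says that if $u$ is not superlinear in some direction, then $-u$ is.

\begin{lem}\label{rays}
Let $P_i\in\Omega$ satisfy $|P_i|\to\infty$, $P_i/|P_i|\to e$ and $u(P_i)\leq M|P_i|$ for some $M>0$. If $\Omega$ is a half-plane, assume that $\dist(P_i,\partial\Omega)\to\infty$ or that $u\to+\infty$ on $\partial\Omega$. Then for every $a>0$ there is $L>0$ such that
$$u(X+se)\leq\max_{\overline D(X,L)}u-as\qquad\text{for all }s\geq0,\ \text{ whenever }\overline D(X,L)\subset\Omega .$$
\end{lem}
\begin{proof}
Put $\Lambda=2(a+M+1)$ and $L=2B\Lambda$. We claim that, along a subsequence, there are disks $\overline D(Z_i,L)\subset\Omega$ with $|Z_i-P_i|\leq C$ on which $u\leq u(P_i)+C$.

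Follow the curve of steepest descent from $P_i$ for a length $4L$, or until it reaches a critical point. For large $i$ it stays in $\Omega$, by our hypotheses. Suppose first that these curves contain points at which $|Du|$ remains bounded. Translate those points of the graph to the origin and take a limit. By Proposition \ref{noloss} the domain of the limit is not a strip, so it contains a closed disk of radius $L$, and the claim follows.

Suppose next that $|Du|\to\infty$ uniformly on these curves. By Lemma \ref{steep}, after translation by $-P_i$ the level curves through their points subconverge to lines. The lines are parallel, because level curves do not cross. So the descent curves converge to an orthogonal segment, and the level curves through them cover the disk of radius $L$ around their midpoint. On this disk $u\leq u(P_i)$. This proves the claim.

Let $R_i=|Z_i-X|$. For large $i$, Lemma \ref{bridge} applies along the segment from $X$ to $Z_i$ with
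$$g(s)=\max_{\overline D(X,L)}u-as+(a+M+1)s^2/R_i .$$
Letting $i\to\infty$ we obtain the result.
\end{proof}

\begin{lem}\label{tracts}
Let $G=cx+\psi(y)$ be a grim cylinder over a strip $S$ that is not parallel to $\partial\Omega$. Let $y_0$ be the minimum point of $\psi$, and let $A=\Omega\cap\{y=y_0\}$. Then each component $V$ of $\{u>G\}$ contains a neighborhood in $A$ of one of the two ends of $A$.
\end{lem}
\begin{proof}
Write $S=\{y_-<y<y_+\}$. Subtracting a constant from $u$ and $G$, we may assume that $\psi(y_0)=0$. At each end of $A$, the function $u-G$ tends to $+\infty$ or to $-\infty$. This follows from Proposition \ref{domain} if the end is on $\partial\Omega$, and from Lemma \ref{rays} if it is at infinity. So, if the statement fails, $V$ is disjoint from neighborhoods in $A$ of both ends. We will deduce that $u-G$ attains a maximum on $V$, which is impossible.

Consider an end on $\partial\Omega$. If $u\to-\infty$ there, then $V$ stays away from $\partial\Omega$. The same holds if $u\to+\infty$. Indeed, near $\overline S\cap\partial\Omega$ the function $u-G$ then increases to $+\infty$ along the lines $y={\rm const}$. A point of $V$ in that region could be joined in $V$ to the end of $A$, by moving first towards $\partial\Omega$ and then parallel to it.

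Consider now an end at infinity, say $x\to+\infty$. Fix $x_0$ so that $\overline S\cap\{x\geq x_0\}\subset\Omega$ and $V\cap A\cap\{x\geq x_0\}=\emptyset$. Let $m\geq0$ be the supremum of $u-G$ on $V\cap\{x=x_0\}$, or $m=0$ if this set is empty. It suffices to prove that
\begin{equation}\label{PL}
u-G\leq m\quad\text{on }V\cap\{x>x_0\}.
\end{equation}
We treat the part $y>y_0$, the other being symmetric. For $\lambda>1$ and $\ep>0$ let
$$\phi=m+cx+\lambda\,\psi(y_+-d/\lambda),\qquad d=y_+-y-\ep(x-x_0),$$
on the triangle $T=\{x>x_0,\ y>y_0,\ d>0\}$. Then $\phi\geq G+m$, and $\phi=+\infty$ on $\{d=0\}$. With $q=\psi'(y_+-d/\lambda)$ we have $D\phi=(c+\ep q,q)$, and \eqref{ode} gives
$$\cM[\phi]=\frac{f(c,q)}\lambda\cdot\frac{1+c^2+\ep^2}{1+c^2}\cdot\frac{1+c^2+q^2}{1+(c+\ep q)^2+q^2}.$$
As $\ep\to0$ this tends to $f(c,q)/\lambda$ uniformly in $q$. Also $f(D\phi)\to f(c,q)$ uniformly, because $f$ is continuous on $\overline{\S^2_+}$. So $\cM[\phi]<f(D\phi)$ for small $\ep$, and therefore $u\leq\phi$ on $V\cap T$. Letting $\ep\to0$ and then $\lambda\to1$ we get \eqref{PL}.
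\end{proof}

\begin{pro}\label{convex}
We have $D^2u>0$ on $\Omega$, $u\to+\infty$ on $\partial\Omega$, and $u(X)/|X|\to+\infty$ as $|X|\to\infty$.
\end{pro}
\begin{proof}
Let $G$ be as in Lemma \ref{tracts}, and tangent to $u$ at a point $P$. By that lemma $\{u>G\}$ has at most two components. By Section \ref{sec:nodal} it has exactly two, both have $P$ in their closure, and $D^2u(P)\neq D^2G(P)$. So $\det D^2u$ never vanishes, by Lemma \ref{sign}. Moreover, each end of $A$ lies in one of the two components. In particular, $u\to+\infty$ on $\partial\Omega$.

It also follows that every segment $\overline S\cap\{x={\rm const}\}$ contained in $\Omega$ has a point where $u\geq G$. Now $G\geq\ell$, where $\ell$ is the affine function tangent to $u$ at $P$. Fix $P$ and let the direction of $G$ vary. By \eqref{wbound} the width of $S$ stays below some $L_0$. We conclude that every closed disk of radius $2L_0$ in $\Omega$ contains a point where $u\geq\ell$.

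If $u(X)/|X|$ did not tend to $+\infty$, Lemma \ref{rays} with $a>|D\ell|$, applied to all $X$ in such a disk far from $\partial\Omega$, would contradict this. So $u$ has a minimum, and $D^2u>0$.
\end{proof}

\subsection{Quadratic growth}\label{sec:quad}

We translate the graph so that $\min u=u(0)=0$.

\begin{pro}\label{quadratic}
$\Omega=\R^2$, and $C^{-1}|X|^2\leq u\leq C|X|^2$ for some $C>0$.
\end{pro}
\begin{proof}
The sets $U_t=\{u<t\}$ are convex and relatively compact in $\Omega$. Their minimal width $L_t$ is continuous in $t$ and increases to infinity. Fix a large $t$, write $L=L_t$, and let $R$ be the diameter of $U_t$. Below, $\kappa$ and $C$ denote small and large positive constants independent of $t$.

\emph{Step 1: $LR\leq Ct$.} The set $U_t$ contains a closed rectangle with sides $\kappa L$ and $R'=\kappa R$. Apply Lemma \ref{bridge} to it, with $\Lambda=\kappa L/(4B)$ and $g(s)=t-\Lambda s(R'-s)/R'$. At the center we get $0\leq t-\Lambda R'/4$.

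\emph{Step 2: $L_{CL^2}\geq\kappa L$.} This is clear if $t\leq2f_1L^2$, so assume the contrary. Take coordinates in which $U_t\subset\{|y|\leq L\}$, and let $(-R_-,R_+)$ be its projection to the $x$-axis. The functions
$$\phi=\pm\sqrt{f_1^2L^2-1}\;x-f_1L^2\log\cos(y/L)$$
satisfy $\cM[\phi]=f_1$, so $\phi-u$ takes its maximum over $\overline{U_t}$ on the boundary. Comparing with the origin, $0\leq f_1LR_\pm+f_1L^2-t$. Thus $R_\pm\geq2r$, where $r=t/(4f_1L)\geq L/2$. By Step 1, $R_\pm\leq Cr$.

The longest chord of $U_t$ parallel to the $y$-axis has length at least $L$. By concavity, the two chords at $x=\pm r$ have length at least $\kappa L$. So their convex hull contains a disk of radius $\kappa L$, with a smaller $\kappa$, centered within distance $L$ of the origin. Let $\Gamma$ consist of these chords and of two segments joining them to the origin. By convexity $u\leq4f_1L|X|$ on $\Gamma$. Lemma \ref{hull} gives $u<CL^2$ on the concentric disk of half the radius, which proves Step 2.

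Since $L$ takes all large values, Step 2 gives $L_t\geq\kappa\sqrt t$. Step 1 then gives $U_t\subset D(0,C\sqrt t)$.

\emph{Step 3: $D(0,\kappa\sqrt t)\subset U_t$.} Let $\delta=\dist(0,\partial U_t)$, and rotate so that $U_t\subset\{y>-\delta\}$. Fix $a>0$, independent of $t$, with $a\sqrt t\,|x|\leq t/4$ on $U_t$. For constants $k,h>0$ let
$$\phi=\frac{3t}4+a\sqrt t\,x-kt\log\frac d{h\sqrt t},\qquad d=y+\delta+h\sqrt t .$$
Then $\phi\leq t$ on $U_t$. At the points of $U_t$ where $\phi>0$ we have $d<he^{1/k}\sqrt t$, and so
$$\cM[\phi]=\frac{(1+a^2t)\,kt/d^2}{1+a^2t+k^2t^2/d^2}\geq\frac12\min\Big\{\frac{a^2}k,\ \frac k{h^2e^{2/k}}\Big\}.$$
This exceeds $f_1$ if we choose first $k$ and then $h$ small. Hence $\phi-u$ has no positive maximum in $\overline{U_t}$. So $\phi(0)\leq0$, which means that $\delta\geq\kappa\sqrt t$.
\end{proof}

\subsection{Existence and uniqueness of the bowl}

The asymptotic comparison with curve shortening flow in the next proof is due to Wang \cite{Wa} in the case of translators.

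\begin{teo}\label{bowl}
There is an entire $\cH$-graph. If $|\nabla_\S\cH|$ is constant on $S^1$, it is unique up to translation.
\end{teo}
\begin{proof}
Fix $e$. For $b>w_e(0)$, the component of $\{w_e\neq b\}$ containing $0$ is bounded, by \eqref{wbound}. The corresponding wing has a horizontal tangent plane at some point. Place that point at the origin and let $b\to\infty$. By Propositions \ref{noloss} and \ref{quadratic}, any limit is entire.

Assume now that $f$ takes a constant value $\beta$ on $S^1$, which is our hypothesis. Let $\Sigma$ be an entire $\cH$-graph with its lowest point at the origin, and write it in cylindrical coordinates as $r=\rho(\theta,z)$. By convexity and Proposition \ref{quadratic}, $\rho$ is comparable to $\sqrt z$, $|\rho_\theta|\leq C\rho$ and $0<\rho_z\leq C/\sqrt z$. The surfaces $\lambda^{-1}\Sigma+\lambda te_3$, $t<0$, are given by
\begin{equation}\label{resc}
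r=\rho^\lambda(\theta,\zeta,t)=\lambda^{-1}\rho(\theta,\lambda\zeta-\lambda^2t),
\end{equation}
where $\zeta$ is the height. They move with normal velocity $2H/f(\eta)$, where $H$ is their mean curvature. This is a quasilinear parabolic equation for $\rho^\lambda$, with $C^1$ coefficients that do not depend on $\lambda$.

As $\lambda\to\infty$, the functions $\rho^\lambda$, $1/\rho^\lambda$ and the spatial gradient of $\rho^\lambda$ are locally bounded on $\{t<0\}$. The interior H\"older gradient and Schauder estimates \cite[Chapters IV and XII]{Li} give subconvergence, together with two space derivatives and one time derivative. By \eqref{resc} the limit is independent of $\zeta$. So it is an ancient flow of closed convex curves, with velocity equal to the curvature divided by $\beta$. By \cite{DHS}, such a flow consists either of circles or of Angenent ovals, and the ovals stay in a strip. Our bounds on $\rho$ then force $\rho^\lambda\to\sqrt{-2t/\beta}$.

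Suppose that $u_1\neq u_2$ are two solutions normalized in this way. Put $v=\rho_1-\rho_2$ and $\mu(z)=\max_\theta|v(\theta,z)|$. The function $u_1-u_2$ vanishes at the origin together with its gradient. On the curve $\{u_1=z\}$ it has the sign of $-v$, and its absolute value is comparable to $\sqrt z\,|v|$. So Section \ref{sec:nodal} gives two facts:
\begin{itemize}
\item $v(\cdot,z)$ changes sign at least four times, for every $z>0$;
\item $\sqrt z\,\mu(z)\leq C\sqrt{z'}\,\mu(z')$ whenever $1\leq z\leq z'$.
\end{itemize}
Since $\mu(z)/z\to0$, there is $z_i$ that maximizes $\mu(z)/z$ on $[i,\infty)$. Let $\lambda_i=\sqrt{z_i}$ and
$$v_i(\theta,\zeta,t)=v(\theta,\lambda_i\zeta-\lambda_i^2t)/\mu(z_i).$$
These functions are locally uniformly bounded on $\{t<0\}$. They are multiples of $\rho_1^{\lambda_i}-\rho_2^{\lambda_i}$, so they solve linear parabolic equations whose coefficients converge locally uniformly to those of the linearization at the shrinking cylinder. By the interior $L^p$ estimates, a subsequence converges with its first space derivatives to a solution $v_\infty$. This limit is independent of $\zeta$, is not identically zero at $t=-1$, and satisfies
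$$\partial_tv_\infty=\frac{\partial_\theta^2v_\infty+v_\infty}{-2t},\qquad|v_\infty|\leq|t|\ \text{ for }t\leq-1.$$
Its $k$-th Fourier mode is a multiple of $|t|^{(k^2-1)/2}$, so it vanishes for $k\geq2$. Thus $v_\infty=A_0|t|^{-1/2}+A_1\cos(\theta-\theta_0)$ with $(A_0,A_1)\neq(0,0)$. For a suitable $t$ this function has at most two zeros, all of them simple. The same then holds for $v_i(\cdot,0,t)$ when $i$ is large, which contradicts the first fact above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{coro}]
If $\Sigma$ is not a vertical plane, it is a multigraph by Section \ref{sec:limits}, and a graph by Proposition \ref{domain}. Theorems \ref{wings} and \ref{exist} settle the case of a strip. Propositions \ref{convex} and \ref{quadratic} and Theorem \ref{bowl} settle the other cases. Finally, a non-convex complete graph exists if and only if some set $\{w_e>b\}$ has a bounded component, that is, if and only if some set $\{w_e\leq b\}$ is disconnected.
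\end{proof}

\section{Complete graphs and height estimates for positive $\cH$}\label{sec:pos}

In this section $\cH\geq H_0>0$ on $\overline{\S^2_+}$, and we prove Theorem \ref{positive}.

\subsection{Convexity and uniqueness}

Let $u$ be a complete solution on a domain $\Omega$, and let $Y=Du/\sqrt{1+|Du|^2}$. If $X_i\to Q\in\partial\Omega$, then $\nu(X_i)\to0$ by the curvature bound. By Section \ref{sec:limits}, the level curves through $X_i$ subconverge to a complete curve $\gamma\subset\partial\Omega$ through $Q$, with curvature $2\cH(\eta)>0$. Its outer normal at $Q$ is the limit of $Y(X_i)$. Level curves do not cross, so no two branches of such \emph{limit curves} meet transversally.

Each limit curve is closed. Indeed, after a full turn of its tangent it is translated by a vector, which we may write as $(T,0)$. It is then the union of the arcs $x=A_1(y)+kT$ and $x=A_2(y)+kT$, $k\in\mathbb Z$, over one compact interval. Here $A_1-A_2$ is strictly concave, has infinite slope at both endpoints, and takes there the values $0$ and $-T$. If $T\neq0$, it would take the larger of these values again at an interior point, with non-zero derivative. This would be a transversal crossing. So all limit curves are translates of one closed convex curve, determined by $\cH$.

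We have $|Y|<1$ and ${\rm div}\,Y\geq2H_0$. If the flow of $Y$ were defined for all positive times, the image of a small disk would have exponentially growing area and linearly growing diameter. So some trajectory reaches a point $Q\in\partial\Omega$ in finite time. The limit values of $Y$ along it form a connected set of outer normals of limit curves at $Q$. As there are no crossings, this set is a single vector. Hence the trajectory reaches a limit curve $\gamma$ from the inside, and $\Omega$ lies inside $\gamma$. Any other limit curve is a translate of $\gamma$ contained in $\overline\Omega$, so it equals $\gamma$.

Therefore $\Omega$ is the disk bounded by $\gamma$, and $Y$ extends continuously as the outer normal of $\gamma$. By completeness $u\to+\infty$ on $\gamma$. The downward translates of the graph converge in $C^2$ to $\gamma\times\R$.

For a unit vector $e$ and $c\in\R$ we have $u_e-c=-\langle\eta,(e,c)\rangle/\nu$. By the convergence above, this function has exactly two zeros on the Jordan curve $\{u=t\}$ when $t$ is large. So $u_e$ has no critical points, by Section \ref{sec:nodal}. Thus $\det D^2u\neq0$. As $u$ has a minimum, it is strictly convex, and $Du$ is a diffeomorphism onto $\R^2$. As $|p|\to\infty$, $(Du)^{-1}(p)$ approaches the point of $\gamma$ with outer normal $p/|p|$. Lemma \ref{legendre} now gives uniqueness.

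\subsection{Height estimates}

The compact pieces $\{u\leq t\}$ of a complete graph show that there is no uniform height estimate. Conversely, it is shown in the proof of \cite[Theorem 3.5]{BGM1} that if there is no such estimate, then there is a complete $\cH$-graph.

Assume that \eqref{crit} holds and that there is a complete $\cH$-graph $\Sigma$. By \eqref{crit} there is $\ep\in(0,1)$ with
\begin{equation}\label{quadform}
\tau^2-2\langle\nabla_\S\cH,e_3\rangle\,\tau+4\cH^2\geq2\ep(1+\tau^2)\qquad\text{on }S^1,\ \text{ for all }\tau\geq0.
\end{equation}
Let $\chi(z)=\cos^{1/\ep}(\ep(z-z_0))$, and let $\tilde\chi$ equal $\chi$ for $z\geq z_0$ and $1$ for $z\leq z_0$. On the compact set $\Sigma\cap\{z\leq z_0+\pi/(2\ep)\}$, the function $\tilde\chi/\nu$ has an interior maximum at some point $P$. By \eqref{jac}, $\nu$ has no local minimum, so $z(P)\geq z_0$. As $\chi\leq\tilde\chi$, the point $P$ is also a local maximum of $\chi/\nu$. Hence $\cL\chi\leq0$ at $P$.

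On the other hand, put $\tau=\tan(\ep(z(P)-z_0))\geq0$. Since $|\nabla z|^2=1-\nu^2$ and $\Delta z=2\cH\nu$, we have at $P$
$$\frac{\cL\chi}\chi=\big(\tau^2-\ep(1+\tau^2)\big)(1-\nu^2)-2\tau\big(\cH\nu+\langle\nabla_\S\cH,e_3\rangle\big)+|\sigma|^2 .$$
As $z_0\to\infty$, we have $\nu\to0$ and $|\sigma|^2-4\cH^2\to0$ at $P$. So \eqref{quadform} gives $\cL\chi>0$ for large $z_0$, a contradiction.

Finally, $u=-\log(1-x^2-y^2)$ is a complete $\cH$-graph over the unit disk for $\cH(\xi)=(1+\xi_3)^2/2$. This function satisfies $\langle\nabla_\S\cH,e_3\rangle=2\cH$ on $S^1$. The proof of Theorem \ref{positive} is complete.

\end{document}
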